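\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\rr{\mathbb R}\def\cc{\mathbb C}\def\E{\mathbb E}
\def\cS{\mathcal S}\def\cR{\mathcal R}\def\cH{\mathcal H}\def\cO{\mathcal O}
\def\cF{\mathcal F}\def\cQ{\mathcal Q}\def\cD{\mathcal D}\def\cB{\mathcal B}
\def\fM{\mathfrak M}\def\fN{\mathfrak N}\def\fh{\mathfrak h}
\def\fg{\mathfrak g}\def\fd{\mathfrak d}
\def\e{\mathrm e}\def\i{\mathrm i}\def\d{\mathrm d}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}
\def\Dom{\operatorname{Dom}}\def\tr{\operatorname{tr}}
\def\ep{\varepsilon}

\begin{document}
\title{Thermal noise, loss of memory,\\ and M\o ller morphisms of open quantum systems}
\author{Claude}
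\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract.}
We consider an $N$-level system $\cS$ coupled linearly to finitely many free Bose
reservoirs at positive, possibly different, temperatures. For a class of models that
includes the spin-boson model, we prove that the M\o ller morphism
$\lim_{t\to\infty}\tau_\cR^{-t}\circ\tau^t$ exists in the strong topology at every
non-zero coupling. Here $\tau$ is the coupled dynamics and $\tau_\cR$ that of the free
reservoirs. This is the limit on which Ruelle's scattering approach to non-equilibrium
statistical mechanics is built, and to our knowledge its existence for these models was
open even at weak coupling. It follows that the joint system in its steady state is
isomorphic, as a $W^*$-dynamical system, to the free reservoirs. At equal temperatures
the morphism is an isomorphism from the full von Neumann algebra of the joint system onto
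that of the reservoirs. The proof uses modular theory and Vitali's theorem to control an
out-of-time-order correlation function, and shows that rare thermal fluctuations erase
the memory of $\cS$.\par}

\section{Introduction}

A small system in contact with large reservoirs is expected to forget its initial state.
In its weak form, this principle says that expectation values converge as time goes to
infinity. In its strong form it is a statement about operators: an observable of the
joint system should become a function of the incoming radiation alone. If $\tau$ is the
coupled dynamics and $\tau_\cR$ that of the free reservoirs, the strong form is the
existence of the \emph{M\o ller morphism}
\begin{equation}\label{moller}
\alpha^+(X)=\lim_{t\to\infty}\tau_\cR^{-t}\circ\tau^t(X),
\end{equation}
with values in the algebra of the reservoirs. Limits of this kind were studied in thermal
equilibrium by Robinson \cite{Rob}. Ruelle \cite{Ru} made them the basis of a theory of
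non-equilibrium steady states.

When the two dynamics are composed in the opposite order, the limit is given by Cook's
method. The existence of \eqref{moller} is a problem of asymptotic completeness. It has
been solved for perturbations of quasi-free dynamics whose Dyson series converges
uniformly in time, such as weakly interacting Fermi gases \cite{BM,AM,FMU} and a weakly
anharmonic oscillator in a Bose field \cite{Ma,FL,Ko}. For an $N$-level system coupled to
Bose fields no such expansion is known. For these models, convergence of expectation
values was established at weak coupling by spectral methods \cite{JP1,BFS,DJ,FM,MMS} and
by polymer expansions \cite{dRK}, neither of which gives \eqref{moller}. Asymptotic
completeness was proved at zero temperature and weak coupling in \cite{FS,dRGK}. Those
proofs rest on bounds on the number of photons above a ground state. At positive
temperature we know of no proof of \eqref{moller} for the spin-boson model at any non-zero
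coupling.

Our main result (Theorem~\ref{main}) is that the limit \eqref{moller} exists in the strong
topology, with no restriction on the strength of the coupling or on the temperatures, and
that its range generates the reservoir algebra.

The difficulty is that strong convergence involves correlation functions in which time
runs forward and backward twice. We deal with them by a method resembling one in the work of
Jak\v si\'c, Panangaden, Panati and Pillet on the counting statistics of heat
\cite{JPPP}. There, a generating function is examined on the line $\Re\alpha=\frac12$,
where $J\Delta^{1/2}$ moves factors into the commutant and leaves a matrix element of the
standard Liouvillean group. Ordinary ergodic properties then give its limit. A bound in
terms of $\dim\cH_\cS$, uniform in time, and Vitali's theorem carry the conclusion to the
physical values of the parameter. Similar steps appear in Lemma~\ref{tame} and
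Proposition~\ref{robust}, with the strength of the memory of the reservoirs as the
analytic parameter.

Other ingredients also have precedents. The expansion in the memory kernel goes back to
\cite{FV} and was used for error bounds in \cite{MSHP}. The relation between asymptotic
completeness and synchronizing input sequences was found for discrete-time Markov chains
in \cite{KM,GKL}, and our last step is a form of coupling from the past \cite{PW}. For
\emph{classical} particles in a wave field, ergodic properties at arbitrary coupling were
obtained in \cite{JP2}.

Section~\ref{setting} describes the model and the hypotheses, and Section~\ref{review}
recalls the scattering approach. The theorem is stated in Section~\ref{result}, its
mechanism is explained in Section~\ref{motiv}, and it is proved in Section~\ref{proofs}.
An auxiliary fact about equilibrium states is proved in Appendix~\ref{app}. For the
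operator algebraic background we refer to \cite{BR}.

\section{Mathematical setting and assumptions}\label{setting}

The system $\cS$ has a Hilbert space $\cH_\cS$ of dimension $N<\infty$, an algebra of
observables $\cO_\cS=\cB(\cH_\cS)$, and a Hamiltonian $H_\cS$.

The reservoir $\cR$ consists of $M\geq1$ free Bose fields at inverse temperatures
$\beta_1,\dots,\beta_M\in\,]0,\infty[$. Its one-particle space is
\[
\fh=L^2(]0,\infty[,\d s;\fg),\qquad \fg=\fg_1\oplus\dots\oplus\fg_M,
\]
where the $\fg_r$ are separable Hilbert spaces. The one-particle Hamiltonian is
multiplication by $s$. (For massless bosons in $\rr^3$, $s=|k|$ and $\fg_r=L^2(S^2)$.) Set
$n=\bigoplus_r(\e^{\beta_rs}-1)^{-1}$ and $\fd=\Dom(s^{-1/2})$.

We work in the Araki--Woods representation \cite{AW}. Thus $\cH_\cR$ is the symmetric
Fock space over $\fh\oplus\bar\fh$, with vacuum $\Omega_\cR$, and for $g\in\fd$
\[
\varphi(g)=a^*(\hat g)+a(\hat g),\qquad
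\hat g=(1+n)^{1/2}g\oplus\overline{n^{1/2}g},\qquad W(g)=\e^{\i\varphi(g)}.
\]
The two-point function is
\begin{equation}\label{twopoint}
\langle\Omega_\cR|\varphi(g)\varphi(g')\Omega_\cR\rangle
=\langle g|g'\rangle+2\Re\langle g|ng'\rangle .
\end{equation}
The operators $W(g)$ generate a factor $\fM_\cR$ for which $\Omega_\cR$ is cyclic and
separating. We denote by $\omega_\cR$ the corresponding state. The free dynamics
$\tau_\cR^t(W(g))=W(\e^{\i ts}g)$ is implemented by the Liouvillean
$L_\cR=\d\Gamma(s\oplus-s)$, and $(\fM_\cR,\tau_\cR,\omega_\cR)$ is mixing.

The algebra of the joint system is the factor $\fM=\cO_\cS\otimes\fM_\cR$. Identity factors
in tensor products are omitted, and $\tau_\cR$ is extended to $\fM$ so as to act trivially
on $\cO_\cS$. The coupling is given by self-adjoint $Q_1,\dots,Q_m\in\cO_\cS$ and form
factors $f_1,\dots,f_m\in\fd\cap\Dom(s)$:
\[
K=H_\cS+L_\cR+\sum_{k=1}^mQ_k\otimes\varphi(f_k),\qquad
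\tau^t(X)=\e^{\i tK}X\e^{-\i tK}.
\]
The following facts hold for all $H_\cS$ and $Q_k$, see \cite{DJ,DJP}.

\begin{theorem}\label{known}
\begin{enumerate}[\rm(1)]
\item $K$ is essentially self-adjoint on its natural domain, and $\tau$ is a
$W^*$-dynamics on $\fM$.
\item If all $\beta_r$ equal $\beta$, there is a unique normal $(\tau,\beta)$-KMS state
$\omega$, and it is faithful.
\item In that case, let $\omega'$ be the KMS state obtained when $H_\cS$ is replaced by
$H_\cS+P$, with $P=P^*\in\cO_\cS$. There is a constant $c$ such that
$S(\nu|\omega')=S(\nu|\omega)+\beta\nu(P)+c$ for all normal states $\nu$, where
$S\geq0$ is Araki's relative entropy.
\end{enumerate}
\end{theorem}

Our first assumption concerns the small system.

\begin{quote}{\bf Assumption (I)} The only elements of $\cO_\cS$ commuting with
$H_\cS,Q_1,\dots,Q_m$ are the scalars. For some $c\in\rr^m$, the lowest eigenvalue of
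$Q=\sum_kc_kQ_k$ is simple.
\end{quote}

The second one asks that $\cS$ be coupled to all frequencies.

\begin{quote}{\bf Assumption (C)} The functions $f_k$ are continuous on $]0,\infty[$, and
the vectors $f_1(s),\dots,f_m(s)\in\fg$ are linearly independent for every $s>0$.
\end{quote}

The third one is a regularity condition. For $\beta>0$ let
$n_\beta=(\e^{\beta s}-1)^{-1}$ and
\begin{equation}\label{Cdef}
C_{jk}(t)=\langle\e^{\i ts}f_j|f_k\rangle+2\Re\langle\e^{\i ts}f_j|n_\beta f_k\rangle .
\end{equation}

\begin{quote}{\bf Assumption (A)} For some $\beta>\max_r\beta_r$ and all $j,k$,
$\int_\rr|t|\,|C_{jk}(t)|\,\d t<\infty$.
\end{quote}

\begin{remark}
In the spin-boson model, $m=1$, $H_\cS=a\sigma_x+b\sigma_z$ and $Q_1=\lambda\sigma_z$.
Assumption {\bf(I)} holds whenever $a\lambda\neq0$. Assumptions {\bf(C)} and {\bf(A)} hold
at all temperatures if, for instance, $f_1$ is continuous and
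$\|f_1(s)\|^2=s^\mu\e^{-s^2}$ with $\mu=1$ (the Ohmic case) or $\mu>2$.
\end{remark}

\section{Review of the scattering approach}\label{review}

For $g\in\fd$ set $\sigma_k(g,u)=2\Im\langle g|\e^{\i us}f_k\rangle$. Let $\fd_0$ be the
real vector space of all $g\in\fd$ such that $\sigma_k(g,\cdot\,)\in L^1(\rr)$ for every
$k$.

By {\bf(C)}, the $f_k(s)$ have a dual basis in their span which depends continuously on
$s$. The functions $s\mapsto\langle g(s)|f_k(s)\rangle$ can therefore be prescribed
arbitrarily in $C_0^\infty(]0,\infty[)$, with $g$ of compact support. Such $g$ belong to
$\fd_0$. This has two consequences. First, $\fd_0$ is dense in $\fd$ for the graph norm.
Second,
\begin{equation}\label{control}
\parbox{0.82\textwidth}{for every $j$ and every real function $y$ with
$\hat y\in C_0^\infty(\rr\setminus\{0\})$, there is $g\in\fd_0$ such that
$\sigma_k(g,\cdot\,)=\delta_{jk}\,y$ for all $k$.}
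\end{equation}

The Heisenberg equation for the field reads
\[
\tau^t(\varphi(\e^{-\i ts}g))=\varphi(g)+\sum_k\int_0^t\sigma_k(g,u)\,\tau^u(Q_k)\,\d u .
\]
Hence, for $g\in\fd_0$, the operators $\tau^t\circ\tau_\cR^{-t}(W(g))$ converge in norm as
$t\to\pm\infty$ to $\e^{\i\varphi_\pm(g)}$, where
\begin{equation}\label{asym}
\varphi_\pm(g)=\varphi(g)+\sum_k\int_0^{\pm\infty}\sigma_k(g,u)\,\tau^u(Q_k)\,\d u .
\end{equation}
These are the outgoing and the incoming fields.

Let $\cO\subset\fM$ be the smallest $\tau$-invariant $C^*$-algebra containing $\cO_\cS$ and
the $W(g)$, $g\in\fd_0$. Then $\cO''=\fM$. The scattering approach requires the
convergence on $\cO$ of
\[
\alpha_t=\tau_\cR^{-t}\circ\tau^t .
\]
If it holds, the steady state is $\omega_\cR\circ\alpha^+$, and questions about the coupled
system in this state become questions about free fields.

\section{Existence of the M\o ller morphisms}\label{result}

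\begin{theorem}\label{main}
Suppose that Assumptions {\bf(I)}, {\bf(C)} and {\bf(A)} hold.
\begin{enumerate}[\rm(1)]
\item For every $X\in\cO$ the strong limits
\[
\alpha^\pm(X)=\lim_{t\to\pm\infty}\tau_\cR^{-t}\circ\tau^t(X)
\]
exist and belong to $\fM_\cR$. The maps $\alpha^\pm$ are $*$-morphisms, and
\[
\alpha^\pm\circ\tau^t=\tau_\cR^t\circ\alpha^\pm,\qquad \alpha^\pm(\cO)''=\fM_\cR .
\]
\item Let $\omega_\pm=\omega_\cR\circ\alpha^\pm$. Then $\nu\circ\tau^t\to\omega_\pm$
pointwise on $\cO$ as $t\to\pm\infty$, for every normal state $\nu$ on $\fM$. The GNS
representation of $\omega_\pm$ is $(\cH_\cR,\alpha^\pm,\Omega_\cR)$, and the associated
$W^*$-dynamical system is $(\fM_\cR,\tau_\cR,\omega_\cR)$.
\item If $\beta_1=\dots=\beta_M$, the limits exist for all $X\in\fM$, and
\[
\alpha^\pm:(\fM,\tau,\omega)\to(\fM_\cR,\tau_\cR,\omega_\cR)
\]
are isomorphisms of $W^*$-dynamical systems.
\end{enumerate}
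\end{theorem}

\begin{remark}
\begin{enumerate}[\rm(1)]
\item The assumptions are invariant under $Q_k\to\lambda Q_k$, $\lambda\neq0$, so the
theorem holds at all non-zero couplings.
\item The steady state inherits every isomorphism invariant of the free reservoirs. For
example, it is a factor state, and the dynamics is asymptotically abelian in the strong
topology of its GNS representation. At equal temperatures,
$\alpha^-\circ(\alpha^+)^{-1}$ is a scattering \emph{automorphism} of $\fM_\cR$ which
preserves $\omega_\cR$ and commutes with $\tau_\cR$.
\item The first half of {\bf(I)} is necessary, since $\alpha_t(Y)=Y$ for any
$Y\in\cO_\cS$ that commutes with $H_\cS$ and the $Q_k$. The second half holds for generic
$Q_k$, and follows from the first if $N=2$. We do not know whether it can be dropped.
\item Assumption {\bf(C)} excludes form factors of compact support. The proof gives
neither convergence in norm nor a useful rate.
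\end{enumerate}
\end{remark}

\section{Motivation of the proof}\label{motiv}

This section is informal. A thermal Bose field is a colder thermal field plus a classical
Gaussian noise. We may therefore replace $\cR$ by a reservoir at the single inverse
temperature $\beta$ of Assumption {\bf(A)}, at the price of a random classical force
acting on $\cS$.

Now and then, this force stays close to $\ep c$ for a long time, with $\ep$ large. During
such an episode $\cS$ comes to equilibrium for the Hamiltonian $H_\cS+\ep Q$, and so is
almost in the pure ground state of $Q$. While it stays there it acts on the field as a
classical source, and it transmits no information from the past to the future.

To exploit this at the level of operators, we need $\cS$ to be frozen along two
trajectories. One is the forward evolution. The other is obtained by evolving forward,
applying an observable at an arbitrary later time, and evolving back. Modular theory is
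used to control the second one.

\section{Proofs}\label{proofs}

We treat $t\to+\infty$. The other limit is obtained by reversing the order of times
throughout.

\subsection{Notation and preliminaries}

\paragraph{Equicontinuity.} On bounded subsets of a von Neumann algebra with a faithful
normal state $\nu$, the strong topology is given by the norm $\nu(X^*X)^{1/2}$. Hence:
\begin{quote}{\bf(E)} Automorphisms that preserve a common faithful normal state are
equicontinuous for the strong topology on bounded sets.
\end{quote}
This applies to $\tau_\cR$, which preserves $N^{-1}\tr\otimes\,\omega_\cR$. It also applies
to $\tau$ when the temperatures are equal.

\paragraph{Driven propagators.} Set $\varphi_k(u)=\varphi(\e^{\i us}f_k)$. For a force
$F\in L^1_{\rm loc}(\rr;\rr^m)$, let $G(u,v)=G_F(u,v)$ be the unitary propagator defined by
\begin{equation}\label{prop}
\i\partial_uG(u,v)=\Big(H_\cS+\sum_kQ_k\otimes\big(F_k(u)+\varphi_k(u)\big)\Big)G(u,v),
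\qquad G(v,v)=1 .
\end{equation}
It is given by a Dyson series in the fields. This series converges on the space
$\cD=\bigcap_{a>0}\Dom(\e^{aN_\cR})$, where $N_\cR$ is the number operator, and it leaves
$\cD$ invariant. For $F=0$ one has
$G(u,v)=\e^{\i uL_\cR}\e^{-\i(u-v)K}\e^{-\i vL_\cR}$, so that
\begin{equation}\label{alphaG}
\alpha_t(X)=G_0(0,-t)^*XG_0(0,-t).
\end{equation}
Duhamel's formula and the canonical commutation relations give, for $v\leq u$,
\begin{align}
\|G_F(u,v)-G_{F'}(u,v)\|&\leq\sum_k\|Q_k\|\int_v^u|F_k(x)-F_k'(x)|\,\d x,\label{lip}\\
G(u,v)^*\varphi(g)G(u,v)&=\varphi(g)
+\sum_k\int_v^u\sigma_k(g,x)\,G(x,v)^*Q_kG(x,v)\,\d x.\label{field}
\end{align}

\paragraph{Wick expansion.} Consider the expectation, in a vector $\psi\otimes\Omega_\cR$,
of a finite product of propagators and elements of $\cO_\cS$. The time intervals of the
propagators form a contour. By Dyson's expansion and Wick's theorem, the expectation is a
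sum over collections of \emph{contractions}, that is, pairs of points of the contour. A
contraction inserts $Q_j$ and $Q_k$ at times $u$ and $v$ into the driven evolution of $\cS$
alone. Up to a sign, it contributes the factor
$\langle\Omega_\cR|\varphi_j(u)\varphi_k(v)\Omega_\cR\rangle$. The terms with $\ell$
contractions are bounded by $\mathrm{const}^\ell/\ell!$, so the series may be rearranged
freely. The expectation depends on the reservoir only through its two-point function and
is invariant under a common translation of all times.

\paragraph{The reference reservoir.} Fix $\beta$ as in Assumption {\bf(A)}. In
Section~\ref{sync} and Appendix~\ref{app} all inverse temperatures are replaced by
$\beta$. We keep the same notation for this \emph{reference reservoir}, whose two-point
function is $C_{jk}(u-v)$. Note that $|C_{jk}(-t)|=|C_{kj}(t)|$ and
$\sigma_k(\e^{\i us}f_j,x)=2\Im C_{jk}(u-x)$. By {\bf(A)},
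\[
\varrho(r)=\sum_{j,k}\|Q_j\|\|Q_k\|\int_r^\infty|C_{jk}(t)|\,\d t
\qquad\text{satisfies}\qquad w=\int_0^\infty\varrho(r)\,\d r<\infty .
\]
Let $p=|\chi\rangle\langle\chi|$ be the projection on the ground state of $Q$, and
$p^\perp=1-p$. For $\ep\geq0$, let $\tau_\ep$ and $\omega_\ep$ be the dynamics and the KMS
state of the reference system with $H_\cS$ replaced by $H_\cS+\ep Q$.

We realize $\fM$ in standard form on $\cH_\cS\otimes\cH_\cS\otimes\cH_\cR$. The middle
factor is a spectator, and $\psi\otimes\Omega_\cR$ is identified with
$\psi\otimes\chi\otimes\Omega_\cR$. Let $\Omega_\ep$ be the standard vector representative
of $\omega_\ep$, $J$ the modular conjugation, and $L_\ep$ the standard Liouvillean. The
modular operator of $\Omega_\ep$ is $\Delta_\ep=\e^{-\beta L_\ep}$.

\subsection{A force that erases the memory}\label{sync}

\begin{lemma}\label{biased}
\begin{enumerate}[\rm(1)]
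\item For every $\ep\geq0$, $\operatorname{Ker}L_\ep=\cc\Omega_\ep$.
\item $\lim_{\ep\to\infty}\omega_\ep(p^\perp)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is proved in Appendix~\ref{app}. For (2), let $q$ be the lowest eigenvalue of $Q$.
Then $Q-q\geq\gamma p^\perp$ for some $\gamma>0$. Theorem~\ref{known}(3) and the positivity
of relative entropy give
\[
\beta\ep\,\omega_\ep(Q-q)\leq S(\nu|\omega_0)+\beta\ep\,\nu(Q-q)
\]
for every normal state $\nu$. States dominated by a multiple of $\omega_0$ have finite
relative entropy and are norm dense among normal states. We can therefore choose such a
$\nu$ with $\nu(Q-q)$ arbitrarily small. Dividing by $\ep$ and letting $\ep\to\infty$
gives the claim.
\end{proof}

For $\ell\geq1$, let $\cB_\ell$ be the set of all products of at most $\ell$ factors
$\tau_\ep^v(Y)$, with arbitrary times $v\in\rr$ and with $Y\in\cO_\cS$, $\|Y\|\leq1$.

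\begin{lemma}\label{tame}
Fix $\ep$, $\ell$, and $X\in\cO_\cS$ with $\omega_\ep(X)=0$. Then
\[
\lim_{T\to\infty}\ \sup\Big\|\frac1T\int_I\tau_\ep^u(X)\,B\,\psi\otimes\Omega_\cR\,\d u\Big\|=0,
\]
where the supremum is over intervals $I\subset[0,T]$, $B\in\cB_\ell$, and unit vectors
$\psi\in\cH_\cS$.
\end{lemma}

\begin{proof}
Call a set of vectors \emph{tame} if for every $\delta>0$ there is $R<\infty$ such that
each of its elements lies within $\delta$ of a vector $B'\Omega_\ep$ with $B'\in\fM'$ and
$\|B'\|\leq R$. Compact sets are tame, because $\Omega_\ep$ is cyclic for $\fM'$.

For $Y$ in the unit ball of $\cO_\cS$, set
$Y_\kappa=\kappa\pi^{-1/2}\int\e^{-\kappa^2t^2}\tau_\ep^t(Y)\,\d t$. The norm
$\|\tau_\ep^v(Y-Y_\kappa)\Omega_\ep\|$ does not depend on $v$. It tends to zero as
$\kappa\to\infty$, uniformly in $Y$ since $N<\infty$. The operator $Y_\kappa$ is entire for
$\tau_\ep$, and
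\[
\tau_\ep^v(Y_\kappa)\Omega_\ep=J\Delta_\ep^{1/2}\tau_\ep^v(Y_\kappa^*)\Omega_\ep
=J\tau_\ep^{v+\i\beta/2}(Y_\kappa^*)J\,\Omega_\ep .
\]
The operator on the right lies in $\fM'$ and has norm at most $\e^{\kappa^2\beta^2/4}$.
Thus the set of all vectors $\tau_\ep^v(Y)\Omega_\ep$ is tame. Since
$\tau_\ep^v(Y)B'\Omega_\ep=B'\tau_\ep^v(Y)\Omega_\ep$, the images of a tame set under all
the operators $\tau_\ep^v(Y)$ again form a tame set. By induction, so do the vectors
$B\,\psi\otimes\Omega_\cR$.

The supremum in the statement is therefore at most
\[
\delta\|X\|+R\,\sup_I\Big\|\frac1T\int_I\e^{\i uL_\ep}X\Omega_\ep\,\d u\Big\| .
\]
The last supremum tends to zero by Lemma~\ref{biased}(1) and the mean ergodic theorem, and
$\delta$ is arbitrary.
\end{proof}

The next result says that ergodicity during a long interval is insensitive to everything
that is done to $\cS$ before and after that interval.

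\begin{proposition}\label{robust}
Fix $\ep\geq0$ and $X\in\cO_\cS$. Let $F$ be a force equal to $\ep c$ on $[0,T]$, let
$a\leq0$ and $b\geq T$, let $A\in\cO_\cS$ be unitary, and let $\psi\in\cH_\cS$ be a unit
vector. Set
\[
\Xi(u)=G(u,b)\,A\,G(b,a)\,\psi\otimes\Omega_\cR .
\]
Then, uniformly in $F$, $a$, $b$, $A$ and $\psi$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\langle\Xi(u)|X\,\Xi(u)\rangle\,\d u=\omega_\ep(X).
\]
\end{proposition}

\begin{proof}
We may assume that $\omega_\ep(X)=0$ and $\|X\|\leq1$. The integrand is the expectation of
\[
G(a,b)\,A^*\,\big[G(b,u)\,X\,G(u,0)\big]\,G(0,b)\,A\,G(b,a).
\]
Its contour has four legs and does not depend on $u$. Call a point of the contour
\emph{inner} if its time lies in $[0,T]$, and \emph{outer} otherwise. In the Wick
expansion, multiply each contraction that joins an inner point to an outer point by
$\zeta\in\cc$, and average over $u$. This defines an entire function
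\[
\cF_T(\zeta)=\sum_{\ell\geq0}\cF_{T,\ell}\,\zeta^\ell ,
\]
and we have to show that $\cF_T(1)\to0$.

The contractions that are not multiplied by $\zeta$ are those of a \emph{decoupled model}.
In that model $\cS$ interacts with one copy of the reference reservoir at inner times, and
with an independent copy at outer times. Resumming these contractions, we obtain
$\ell!\,\cF_{T,\ell}$ as an integral over $\ell$ mixed contractions. The integrand is a
product of $\ell$ weights $\pm\|Q_j\|\|Q_k\|C_{jk}$ and the $u$-average of an expectation
in the decoupled model, with $2\ell$ insertions of the operators $Q_k/\|Q_k\|$. (Vanishing
$Q_k$ are omitted.) This expectation has modulus at most $1$.

There are $16$ ways to choose the legs of the inner and the outer point. The total weight
of one mixed contraction is thus at most
\[
16\int_0^T\big(\varrho(x)+\varrho(T-x)\big)\d x\leq32w .
\]
It follows that, for all values of the parameters,
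\begin{equation}\label{bound}
|\cF_{T,\ell}|\leq\frac{(32w)^\ell}{\ell!},\qquad|\cF_T(\zeta)|\leq\e^{32w|\zeta|}.
\end{equation}

Now fix $\ell$ and the $2\ell$ insertions. The outer points form four stretches of the
contour: one from $a$ to $0$, two from $T$ to $b$ and back, and one from $0$ to $a$. Each
stretch contributes an operator of norm at most $1$ acting on $\cS$ and the outer
reservoir. Write it as $\sum_{i,j}E_{ij}\otimes b_{ij}$, where the $E_{ij}$ are matrix
units of $\cO_\cS$ and $\|b_{ij}\|\leq1$. The expectation then splits into $N^8$ terms.
Each is a number of modulus at most $1$, independent of $u$, times an expectation
involving only $\cS$ and the inner reservoir.

For $v\in[0,T]$ and $Y\in\cO_\cS$, the inner propagator satisfies
$G(0,v)YG(v,0)=\tau_\ep^v(Y)$. Hence the inner expectation has the form
\[
\langle\psi\otimes\Omega_\cR|B_1\,\tau_\ep^u(X)\,B_2\,\psi\otimes\Omega_\cR\rangle,
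\qquad B_1,B_2\in\cB_{\ell+4}.
\]
The insertions on the leg that carries $X$ divide $[0,T]$ into at most $\ell+1$ intervals.
As $u$ runs over one of them, $B_1$ and $B_2$ do not change. The $u$-average is therefore
bounded by $N^8(\ell+1)$ times the supremum in Lemma~\ref{tame}, taken for $\cB_{\ell+4}$.
We conclude that $\cF_{T,\ell}\to0$ for each $\ell$, uniformly in all parameters.

By \eqref{bound} and Vitali's theorem, $\cF_T\to0$ on compact subsets of $\cc$ along any
sequence of parameters with $T\to\infty$. In particular $\cF_T(1)\to0$ uniformly.
\end{proof}

We now compare two evolutions started at different times. Fix unitaries
$A,U\in\cO_\cS$ and a unit vector $\Psi=\psi\otimes\Omega_\cR$. For $t,t'>0$ set
\[
G_1(u)=G_F(u,-t),\qquad G_2(u)=G_F(u,-t')\,U,
\]
and consider the overlap
\begin{equation}\label{overlap}
\cQ_F(t,t')=\big\langle G_1(0)^*AG_1(0)\Psi\,\big|\,G_2(0)^*AG_2(0)\Psi\big\rangle .
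\end{equation}
Let
\[
\Phi_i(u)=G_i(u)\Psi,\qquad\Xi_i(u)=G_F(u,0)A\Phi_i(0),\qquad
\theta(u)=\sum_{i=1,2}\big(\|p^\perp\Phi_i(u)\|+\|p^\perp\Xi_i(u)\|\big).
\]

\begin{lemma}\label{forget}
If $-\min(t,t')\leq v\leq0$, then
\[
|1-\cQ_F(t,t')|\leq2\theta(v)+8\int_v^0\varrho(u-v)\,\theta(u)\,\d u .
\]
\end{lemma}

\begin{proof}
The unitary $Z=G_1(v)G_2(v)^*$ satisfies
\begin{equation}\label{Z}
\langle\Phi_1(v)|Z\Phi_2(v)\rangle=1,\qquad
\langle\Xi_1(v)|Z\,\Xi_2(v)\rangle=\cQ_F(t,t').
\end{equation}
By \eqref{field}, $G_i(v)^*\varphi(g)G_i(v)=\varphi(g)+D_i$, where
$\|D_i\|\leq\sum_k\|Q_k\|\int_{-\infty}^v|\sigma_k(g,x)|\,\d x$. Hence the commutator
$[\varphi(g),Z]=G_1(v)(D_1-D_2)G_2(v)^*$, defined as a form on $\cD$, is bounded.

Let $z=\langle\chi|Z|\chi\rangle$ be the compression of $Z$ to $\cH_\cR$, and let
$q_k=\langle\chi|Q_k\chi\rangle$. Let $\Gamma(u)$ be the unitary on $\cH_\cR$ solving
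$\i\partial_u\Gamma(u)=\sum_kq_k\varphi_k(u)\Gamma(u)$ with $\Gamma(v)=1$, and set
$z(u)=\Gamma(u)z\Gamma(u)^*$. Conjugation by $\Gamma(u)$ shifts each field by a scalar.
Therefore $\|[\varphi(g),z(u)]\|=\|[\varphi(g),z]\|\leq\|[\varphi(g),Z]\|$, and for
$u\geq v$
\begin{equation}\label{comm}
\sum_j\|Q_j\|\,\big\|[\varphi_j(u),z(u)]\big\|\leq4\varrho(u-v).
\end{equation}

Let $(\Psi_1,\Psi_2)$ be either $(\Phi_1,\Phi_2)$ or $(\Xi_1,\Xi_2)$, and put
$\vartheta(u)=\|p^\perp\Psi_1(u)\|+\|p^\perp\Psi_2(u)\|$. Since $p(Z-z)p=0$ and
$\|Z-z\|\leq2$,
\begin{equation}\label{start}
|\langle\Psi_1(v)|(Z-z)\Psi_2(v)\rangle|\leq2\vartheta(v).
\end{equation}
The vectors $\Psi_i(u)$ lie in $\cD$ and solve \eqref{prop}, and $z(u)$ commutes with
$\cO_\cS$. Thus, for almost every $u$,
\[
\partial_u\langle\Psi_1(u)|z(u)\Psi_2(u)\rangle
=\i\sum_j\big\langle\Psi_1(u)\,\big|\,(Q_j-q_j)\otimes[\varphi_j(u),z(u)]\,\Psi_2(u)\big\rangle .
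\]
Since $p(Q_j-q_j)p=0$ and $\|Q_j-q_j\|\leq2\|Q_j\|$, the bound \eqref{comm} shows that
this derivative has modulus at most $8\varrho(u-v)\vartheta(u)$.

Finally, $z(0)$ commutes with $A$, so that
$\langle\Xi_1(0)|z(0)\Xi_2(0)\rangle=\langle\Phi_1(0)|z(0)\Phi_2(0)\rangle$. Integrating
from $v$ to $0$ for both pairs, and using \eqref{Z} and \eqref{start}, gives the result.
\end{proof}

\begin{proposition}\label{word}
For every $\delta>0$ there are $\ep$, $T$ and $\delta'>0$ with the following property. If
$I\subset[-\min(t,t'),0]$ is an interval of length $T$ and
$\|F-\ep c\|_{L^2(I)}<\delta'$, then
\[
|1-\cQ_F(t,t')|\leq\delta .
\]
\end{proposition}

\begin{proof}
Let $\eta>0$. By Lemma~\ref{biased}(2), choose $\ep$ with $\omega_\ep(p^\perp)<\eta^2$.

Suppose first that $F=\ep c$ on $I$. After a translation of time, each of
$\Phi_1,\Phi_2,\Xi_1,\Xi_2$ is of the form considered in Proposition~\ref{robust}. Apply
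that proposition with $X=p^\perp$ and use the Cauchy--Schwarz inequality. For $T$ large,
independently of all other data, this gives $T^{-1}\int_I\theta(u)\,\d u\leq4\eta$.

Now average the inequality of Lemma~\ref{forget} over $v\in I$, and use $\theta\leq4$ to
the right of $I$. We obtain
\[
|1-\cQ_F(t,t')|\leq(8+32w)\eta+\frac{32}{T}\int_0^T\!\int_r^\infty\varrho(x)\,\d x\,\d r .
\]
The right-hand side is less than $\delta/2$ if $\eta$ is small and then $T$ is large.

For general $F$, replace $F$ by $\ep c$ on $I$. By \eqref{lip}, this changes
\eqref{overlap} by at most $4\sum_k\|Q_k\|\,T^{1/2}\delta'$, which is less than $\delta/2$
for small $\delta'$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

From here on, $\cR$ is again the original reservoir, with inverse temperatures $\beta_r$.
The function $\cQ_F$ still refers to the reference reservoir.

Since $\beta>\beta_r$ for all $r$, the operator $n-n_\beta$ is positive and injective. Let
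$\xi(u)\in\rr^m$ be a measurable, centered, stationary Gaussian process with covariance
\[
\E\big(\xi_j(u)\xi_k(v)\big)=2\Re\langle\e^{\i us}f_j|(n-n_\beta)\e^{\i vs}f_k\rangle .
\]
Its paths are almost surely in $L^2_{\rm loc}$.

\begin{lemma}\label{noise}
For all $\ep$, $T$ and $\delta'>0$, there is almost surely an integer $\ell\geq1$ such that
\[
\|\xi-\ep c\|_{L^2([-\ell T,-(\ell-1)T])}<\delta' .
\]
\end{lemma}

\begin{proof}
For $y\in L^2([0,T];\rr^m)$ let $\hat y_k(s)=\int_0^Ty_k(u)\e^{\i us}\d u$. The variance of
$\int_0^Ty\cdot\xi\,\d u$ is
\[
2\int_0^\infty\Big\|(n-n_\beta)^{1/2}\sum_k\hat y_k(s)f_k(s)\Big\|_\fg^2\,\d s .
\]
If it vanishes, then by {\bf(C)} the entire functions $\hat y_k$ vanish on $]0,\infty[$,
and so $y=0$. The law of $\xi$ on $L^2([0,T];\rr^m)$ is thus a non-degenerate Gaussian
measure, and it gives positive mass to every ball \cite{Bo}.

The covariance of $\xi$ tends to zero at infinity by the Riemann--Lebesgue lemma, so the
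process is mixing \cite{CFS}. The claim follows from Birkhoff's theorem for the shift by
$T$.
\end{proof}

\begin{proposition}\label{system}
For every $A\in\cO_\cS$, $\alpha_t(A)$ converges strongly as $t\to\infty$ to an element of
$\fM_\cR$.
\end{proposition}

\begin{proof}
We may assume that $A$ is unitary. By \eqref{twopoint} and \eqref{Cdef}, the two-point
function of $\cR$ is the sum of $C_{jk}(u-v)$ and the covariance of $\xi$. We compare the
Wick expansions, which converge absolutely because $\int_I|\xi|\,\d u$ has all exponential
moments for bounded $I$. Together with \eqref{alphaG}, this gives
\[
\big\|\big(\alpha_t(A)-U^*\alpha_{t'}(A)U\big)\,\psi\otimes\Omega_\cR\big\|^2
=2\Re\,\E\big(1-\cQ_\xi(t,t')\big)
\]
for every unitary $U\in\cO_\cS$ and every unit vector $\psi$.

By Proposition~\ref{word} and Lemma~\ref{noise}, applied along a sequence $\delta\to0$,
one has $\cQ_\xi(t,t')\to1$ almost surely as $t,t'\to\infty$. Since $|\cQ_\xi|\leq1$, the
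left-hand side tends to zero.

The vectors $B'\psi\otimes\Omega_\cR$ with $B'\in\fM'$ are total. Taking $U=1$, we conclude
that $\alpha_t(A)$ converges strongly. Taking $U$ arbitrary, we conclude that the limit
belongs to $\cO_\cS'\cap\fM=\fM_\cR$.
\end{proof}

\noindent{\bf Part (1).} Consider the set of all $X\in\fM$ such that $\alpha_t(X)$ and
$\alpha_t(X^*)$ converge strongly to elements of $\fM_\cR$. It is a $C^*$-algebra, and the
limit $\alpha^+$ is a $*$-morphism on it. Since
$\alpha_t\circ\tau^v=\tau_\cR^v\circ\alpha_{t+v}$, this algebra is $\tau$-invariant and
$\alpha^+\circ\tau^v=\tau_\cR^v\circ\alpha^+$. It contains $\cO_\cS$ by
Proposition~\ref{system}.

For $g\in\fd_0$, Eqs.~\eqref{alphaG} and \eqref{field} give
\[
\alpha_t(W(g))=\e^{\i(\varphi(g)+D_t)},\qquad
D_t=\sum_k\int_{-t}^0\sigma_k(g,u)\,\tau_\cR^u\circ\alpha_{t+u}(Q_k)\,\d u .
\]
By dominated convergence, $D_t$ tends strongly to
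\[
D=\sum_k\int_{-\infty}^0\sigma_k(g,u)\,\alpha^+(\tau^u(Q_k))\,\d u\in\fM_\cR .
\]
Duhamel's formula then shows that $\alpha_t(W(g))$ tends strongly to
$\e^{\i(\varphi(g)+D)}\in\fM_\cR$. The same holds for $-g$, so the algebra contains $\cO$.

The von Neumann algebra $\alpha^+(\cO)''$ contains $D$ and all the operators
$\e^{\i r(\varphi(g)+D)}$, $r\in\rr$. By Trotter's formula it contains $W(g)$. Hence it
equals $\fM_\cR$.

\medskip
\noindent{\bf Part (2).} Write
\[
\nu(\tau^t(X))=\nu\circ\tau_\cR^t\big(\alpha_t(X)-\alpha^+(X)\big)
+\nu\circ\tau_\cR^t\big(\alpha^+(X)\big).
\]
The first term tends to zero by {\bf(E)}. The second tends to $\omega_\cR(\alpha^+(X))$
because the free reservoir is mixing. Since $\alpha^+(\cO)''=\fM_\cR$, the vector
$\Omega_\cR$ is cyclic for $\alpha^+(\cO)$, and the remaining statements follow.

\medskip
\noindent{\bf Part (3).} At equal temperatures {\bf(E)} applies to both $\tau$ and
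$\tau_\cR$. The maps $\alpha_t$ are therefore strongly equicontinuous on bounded sets. By
Kaplansky's density theorem their convergence extends from $\cO$ to $\fM$, and the limit
is a normal $*$-morphism $\fM\to\fM_\cR$.

It is injective because $\fM$ is a factor. Its range is a von Neumann algebra containing
$\alpha^+(\cO)$, so it is surjective. It intertwines the dynamics as before. Part (2) with
$\nu=\omega$ gives $\omega=\omega_\cR\circ\alpha^+$. The theorem is proved.
\hfill$\Box$

\appendix
\section{Invariant observables of the reference system}\label{app}

We prove Lemma~\ref{biased}(1). Assumption {\bf(I)} is preserved when $\ep Q$ is added to
$H_\cS$, so we drop the index $\ep$. Let $\fN$ be the von Neumann algebra of
$\tau$-invariant elements of $\fM$. By the KMS condition, $\omega$ is a faithful trace on
$\fN$. By the mean ergodic theorem, the time averages of any $X\in\fM$ converge strongly
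to an element $X^0\in\fN$, and $\operatorname{Ker}L$ is the closure of $\fN\Omega$. We have
to show that $\fN=\cc$.

\paragraph{Step 1: $\fN$ commutes with the asymptotic fields.} For $g\in\fd_0$ consider the
maps
\[
X\mapsto[X,W(\e^{-\i ts}g)]=\tau_\cR^{-t}\big([\tau_\cR^t(X),W(g)]\big).
\]
By {\bf(E)} they are strongly equicontinuous on bounded sets. By the Riemann--Lebesgue
lemma they tend to zero, as $|t|\to\infty$, on the span of the operators $A\otimes W(g')$.
Hence they tend strongly to zero on $\fM$.

Apply $\tau^t$ and use {\bf(E)} once more. For $X\in\fN$ this gives
$[X,\e^{\i\varphi_\pm(g)}]=0$. As $\fd_0$ is a real vector space, $X$ commutes with the
self-adjoint operators $\varphi_\pm(g)$.

\paragraph{Step 2: $\fN$ commutes with $R_j(u)=\tau^u(Q_j)-Q_j^0$.} By Step 1 and
\eqref{asym}, each $X\in\fN$ commutes with $\sum_k\int_\rr\sigma_k(g,u)\tau^u(Q_k)\,\d u$.
By \eqref{control}, every matrix element of $[X,\tau^u(Q_j)]$ is a bounded function of $u$
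whose Fourier transform is supported at the origin. It is thus constant, and equal to its
mean. This says that $[X,\tau^u(Q_j)]=[X,Q_j^0]$.

\paragraph{Step 3: $Q_j^0\in\cO_\cS$.} By \eqref{asym},
\[
\varphi(g)=\Big(\varphi_-(g)+\sum_k\int_{-\infty}^0\sigma_k(g,u)R_k(u)\,\d u\Big)
+\sum_kQ_k^0\int_{-\infty}^0\sigma_k(g,u)\,\d u .
\]
The first term commutes with $\fN$, and the second belongs to $\fN$. Exponentiating, we
get $W(g)=xy$ with unitaries $x\in\fN'$ and $y\in\fN$.

The operator $Q_j=Q_j^0+R_j(0)$ commutes with $W(g)$. Hence
\[
Y=yQ_j^0y^*-Q_j^0=R_j(0)-xR_j(0)x^*
\]
belongs to $\fN\cap\fN'$. Since $\omega$ is a trace on $\fN$ and $Y$ is central,
$\omega(Y^*Y)=\omega(Y^*yQ_j^0y^*)-\omega(Y^*Q_j^0)=0$. Thus $Y=0$, and $Q_j^0$ commutes
with $W(g)$ for all $g\in\fd_0$. As $\fM_\cR$ is a factor, $Q_j^0\in\cO_\cS$.

\paragraph{Step 4: conclusion.} An element $X\in\fN\cap\cO_\cS$ commutes with
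$\e^{\i tK}$. Differentiating on $\psi\otimes\Omega_\cR$ gives
\[
[H_\cS,X]\psi\otimes\Omega_\cR+\sum_k[Q_k,X]\psi\otimes\varphi(f_k)\Omega_\cR=0 .
\]
The vectors $\Omega_\cR,\varphi(f_1)\Omega_\cR,\dots,\varphi(f_m)\Omega_\cR$ are linearly
independent by {\bf(C)}. Hence $X$ commutes with $H_\cS$ and all the $Q_k$, and it is a
scalar by {\bf(I)}.

In particular the $Q_k^0$ are scalars, and so is the unitary $y$ of Step 3. Every $W(g)$,
$g\in\fd_0$, then lies in $\fN'$. Therefore $\fN\subset\cO_\cS$, and so $\fN=\cc$.
\hfill$\Box$

\end{document}
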